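\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assp}{Assumption}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Normal approximation for exclusion processes on a ring]{Normal approximation beyond the relaxation time for the current of non-integrable exclusion processes on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To determine when the current of a driven particle system on a large ring becomes Gaussian, we study finite-range exclusion processes with nonzero drift, without assuming integrability. On a ring of $L$ sites at positive density, we prove that the moment generating function of the stationary current has no zeros in a disc of radius of order $L^{-1/2}$, at any time $t$. After centering, its logarithm is $O(1+tL^{-3/2})$ in this disc. Hence all cumulants obey the upper bounds predicted by KPZ scaling, and the current is Gaussian in the whole regime $t\gg L^{3/2}$, with Kolmogorov error $O(L^{3/4}t^{-1/2})$ and Cram\'er-type moderate deviations. The results extend to all particle numbers, and they cover multilane, disordered and non-attractive dynamics.
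\end{abstract}
\maketitle

\section{Introduction}
Exclusion processes with drift are basic models of the Kardar--Parisi--Zhang (KPZ) universality class. On a ring of $L$ sites, their main observable is the integrated current $J_t$, the net number of particles that cross a given bond by time $t$. For fixed $L$ the dynamics is a finite Markov chain, and classical theory gives the central limit theorem (CLT)
\[
\frac{J_t-vt}{\sigma\sqrt t}\longrightarrow\mathcal N(0,1)\quad\text{in distribution as }t\to\infty,
\]
with $v$ and $\sigma$ depending on $L$. This does not say how large $t$ must be on a large ring. At positive density, KPZ scaling predicts fluctuations of order $t^{1/3}$ up to the relaxation time $L^{3/2}$. After that time it predicts Gaussian fluctuations, with a $j$th cumulant of order $tL^{(j-3)/2}$ for $j\ge2$, whatever the microscopic rates. Does the Gaussian regime cover all $t\gg L^{3/2}$ for models with no exact solution? How accurate is the Gaussian approximation there?

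Most of what is known concerns solvable models. The constant $\sigma^2$ was computed in \cite{DEM} for the totally asymmetric simple exclusion process (TASEP), and in \cite{DM} for its partially asymmetric version (ASEP). The Bethe ansatz gives all long-time cumulants of TASEP \cite{DL}, and their scaling form was conjectured in \cite{DA} to be universal. These computations let $t\to\infty$ before $L\to\infty$. The crossover laws of TASEP at $t\asymp L^{3/2}$ were found in \cite{BL,Liu}, and the limiting objects on this scale are developed in \cite{BLL,ACS}. The order of the mixing time of TASEP was determined in \cite{SS}. For the KPZ equation, a CLT on a fixed torus is proved in \cite{GK}, and the variance is shown in \cite{DGK} to be of order $t/\sqrt L$ beyond the relaxation time; the survey \cite{GK2} discusses the expected universality of this order. For general finite-range exclusion on $\Z$, the resolvent comparison of \cite{Se} was used in \cite{QV} to transfer superdiffusivity from TASEP. That comparison controls second moments, which do not determine a limit law. We know of no earlier CLT for the current of a non-integrable driven exclusion process in the full regime $t\gg L^{3/2}$.

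This paper proves such a theorem, with error bounds, for all irreducible finite-range exclusion processes with nonzero drift in equilibrium. At positive density we show that
\[
\big|\log\E e^{z(J_t-vt)}\big|\le C\big(1+tL^{-3/2}\big)\quad\text{for all }t\ge0,\ z\in\mathbb C,\ |z|<cL^{-1/2},
\]
and we deduce that
\[
\sup_{x\in\mathbb R}\Big|\PP\Big(\frac{J_t-vt}{\sigma\sqrt t}\le x\Big)-\Phi(x)\Big|\le\frac{CL^{3/4}}{\sqrt t},
\]
where $\Phi$ is the standard normal distribution function. Theorems \ref{thm1} and \ref{thm2} give the full statements. Two features deserve mention. First, the estimates are non-asymptotic and control all cumulants at once, so they also give relative errors in the tails. Second, the process need not be translation invariant or attractive.

The main difficulty is to control exponential moments of the current over one relaxation time. The Poisson equation of a general process cannot be solved explicitly. We use instead an explicit martingale of TASEP, which is a zero-temperature analogue of the Brownian bridge functionals in \cite{DGK,GK2}. From it we build a supersolution for the tilted TASEP generator. The general generator differs from that of TASEP by a sum of local loops, as in \cite{Va,Se}. The key observation is that a small fixed power of the supersolution gains a negative quadratic term, and this term absorbs the loops. We thus bound the tilted semigroup in operator norm. Together with mixing, this allows Nagaev's spectral method \cite{Na} to be applied uniformly in $L$.

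The results apply to translation-invariant jump laws, to multilane systems, and to dynamics with disordered or configuration-dependent symmetric rates.

Section \ref{s2} fixes the notation and collects the facts on TASEP that we need. Section \ref{s3} contains the main results and the applications. Sections \ref{s4} and \ref{s5} prove the two theorems. The propositions behind them are proved in Section \ref{s6}, and the TASEP martingale is treated in Appendix \ref{app}.

\section{Preliminaries}\label{s2}
An integer $R\ge1$ is fixed throughout. The letters $C$ and $c$ denote positive constants that depend only on $R$ and may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$.

\subsection{Settings}
Let $L\ge4R^2$ and $1\le N\le L-1$, and put
\[
n:=\min\{N,L-N\},\qquad \tau:=\frac{L^2}{\sqrt n},\qquad v_0:=\frac{N(L-N)}{L(L-1)}.
\]
At positive density, $n\asymp L$ and $\tau\asymp L^{3/2}$. We identify the configurations on the ring with the set $\Omega$ of $L$-periodic sequences $\eta\in\{0,1\}^\Z$ having $N$ particles per period. Let $\pi$ be the uniform measure on $\Omega$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\pi)$ and its operator norm, and $\Pi$ is the orthogonal projection onto the constants.

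Let $\cH$ be the set of height functions $h:\Z\to\Z$ for which $\eta_x:=h(x-1)-h(x)$ defines an element of $\Omega$. For $x<y<x+L$, let $h^{x,y}=h^{y,x}$ be obtained by exchanging $\eta_x$ and $\eta_y$ periodically, while changing $h$ only on $\{x,\dots,y-1\}+L\Z$. A jump to the right raises these heights by one, and a jump to the left lowers them by one. Set
\[
A_{x,y}f(h):=\eta_x(1-\eta_y)\big(f(h^{x,y})-f(h)\big).
\]
We consider the Markov process $h_t$, with configuration $\eta_t$, generated by
\[
\cL:=\sum_{x=1}^L\sum_{y}\big(p(x,y)+s_\eta(x,y)\big)A_{x,y}.
\]
The rates $p$ and $s_\eta$ take values in $[0,R]$, vanish unless $0<|x-y|\le R$, and are invariant under $(x,y)\mapsto(x+L,y+L)$. The rate $s_\eta(x,y)=s_\eta(y,x)$ may depend on $\eta$ in any way, provided that it is unchanged when $\eta_x$ and $\eta_y$ are exchanged. The integrated current is $J_t:=h_t(0)-h_0(0)$. Under $\PP$ and $\E$ the configuration $\eta_0$ has law $\pi$, while $\E_h$ refers to the process started from $h$. The semigroup of $\eta_t$ is denoted by $P_t$.

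Let $\cA$ be the space of functions $f$ on $\cH$ for which $f(h+1)-f(h)$ is constant. Functions on $\Omega$ are those for which this constant is zero. For $f\in\cA$, both $\cL f$ and
\[
\Gamma(f):=\sum_{x=1}^L\sum_y\big(p(x,y)+s_\eta(x,y)\big)|A_{x,y}f|^2
\]
are functions on $\Omega$.

\subsection{Properties of TASEP on the ring}
For TASEP we write
\[
\cL_0:=\sum_{x=1}^LA_{x,x+1},\qquad \Gamma_0(f):=\sum_{x=1}^L|A_{x,x+1}f|^2,
\]
and use the notation $P_t^0$ and $\E^0_h$. TASEP can be constructed from rate one Poisson clocks: when the clock at $x$ rings, $h(x)$ and its periodic copies are updated by $h(x)\leftarrow\min\{h(x-1),h(x+1)+1\}$. Copies that use the same clocks therefore preserve the order of height functions.

The following theorem of Schmid and Sly is the only result on exclusion processes that we quote.

\begin{prop}[{\cite[Theorem 1.1]{SS}}]\label{pSS}
For each $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon$, independent of $L$ and $N$, with the following property. From every initial configuration, the law of TASEP at any time $t\ge C_\varepsilon\tau$ is within total variation distance $\varepsilon$ of $\pi$.
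\end{prop}

In \cite{SS} this is stated along an arbitrary sequence $N=N(L)$. The uniform version follows by choosing the worst $N$ for each $L$.

Let $g$ be uniformly distributed on $\{g\in\cH:g(0)=0\}$, with expectation $\mathbf E$, and define
\begin{equation}\label{phi}
\varphi(h):=\mathbf E\Big[\min_x\big(h(x)-g(x)\big)\Big],\qquad a(\eta):=\varphi(h)-h(0).
\end{equation}
The function $\varphi$ is nondecreasing and satisfies $\varphi(h+1)=\varphi(h)+1$. Hence it changes by at most one in a jump, and $a$ depends only on $\eta$. The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{pT}
The function $\varphi$ has the following properties.
\begin{itemize}
\item[(i)] $\cL_0\varphi=v_0$.
\item[(ii)] $\pi\big(e^{|a|/\sqrt n}\big)\le C$.
\item[(iii)] $\pi(\Gamma_0(\varphi))\asymp n/\tau$.
\item[(iv)] There is an absolute constant $c_0\in(0,1]$ such that, with $\theta_0:=c_0/\sqrt n$,
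\[
\E_h^0\exp\big(\theta_0|\varphi(h_t)-\varphi(h)-v_0t|\big)\le2^{1+t/\tau}\quad\text{for all }h\in\cH,\ t\ge0.
\]
\end{itemize}
\end{prop}

\section{Main results and applications}\label{s3}
\subsection{Assumption and main results}
We require the rates $p$ to be divergence-free, locally irreducible and driven.

\begin{assp}\label{a1}
The rates $p$ satisfy the following conditions.
\begin{itemize}
\item[(i)] $\sum_yp(x,y)=\sum_yp(y,x)$ for every $x$.
\item[(ii)] For every $x$ there is a path $x=x_0,x_1,\dots,x_k=x+1$ with $k\le R$ such that $p(x_{i-1},x_i)+p(x_i,x_{i-1})\ge1/R$ for all $i$.
\item[(iii)] The flux $m:=\sum_{x\le0<y}\big(p(x,y)-p(y,x)\big)$ satisfies $|m|\ge1/R$.
\end{itemize}
\end{assp}

By (i), the flux through every bond equals $m$. Lemma \ref{lloc} below shows that $\pi$ is invariant and that $\E J_t=vt$, where $v:=mv_0$.

\begin{theorem}\label{thm1}
Let Assumption \ref{a1} hold. There are analytic functions $\Lambda$ and $U_t$, $t\ge0$, on the disc $\{z\in\mathbb C:|z|<c/\sqrt n\}$, vanishing at $0$ together with their first derivatives, such that
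\begin{equation}\label{main}
\E e^{z(J_t-vt)}=\exp\big(t\Lambda(z)+U_t(z)\big),\qquad|\Lambda(z)|\le\frac C\tau,\qquad|U_t(z)|\le C.
\end{equation}
Moreover, $\sigma^2:=\Lambda''(0)\asymp n/\tau$. In particular, for all $j\ge2$ and $t\ge0$, the $j$th cumulant of $J_t$ satisfies
\begin{equation}\label{cum}
\big|\kappa_j(J_t)-t\Lambda^{(j)}(0)\big|\le j!\,(C\sqrt n)^j,\qquad\big|\Lambda^{(j)}(0)\big|\le\frac{j!\,(C\sqrt n)^j}{\tau}.
\end{equation}
\end{theorem}

The second theorem describes the law of $Z_t:=(J_t-vt)/(\sigma\sqrt t)$.

\begin{theorem}\label{thm2}
Let Assumption \ref{a1} hold. For all $t>0$,
\begin{equation}\label{BE}
\sup_{x\in\mathbb R}\big|\PP(Z_t\le x)-\Phi(x)\big|\le C\sqrt{\tau/t}.
\end{equation}
For $t\ge C\tau$ and $0\le x\le c\sqrt{t/\tau}$,
\begin{equation}\label{Cr}
\Big|\log\frac{\PP(\pm Z_t>x)}{1-\Phi(x)}\Big|\le C(1+x^3)\sqrt{\tau/t}.
\end{equation}
\end{theorem}

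\begin{rem}
At positive density, \eqref{cum} gives $\Lambda^{(j)}(0)=O(L^{(j-3)/2})$, which is the order found for TASEP in \cite{DL}. The nonzero third cumulant computed there indicates that the rate in \eqref{BE} cannot be improved. We do not prove lower bounds on cumulants of order three or more. Nor do we identify the limit of $\tau\Lambda(z/\sqrt n)$, which is the subject of the conjecture in \cite{DA}.
\end{rem}

\subsection{Applications}
In each example below, Assumption \ref{a1} holds with an $R$ that does not depend on $L$.

\subsubsection{Translation-invariant jump laws}
Let $s=0$ and $p(x,y)=q(y-x)$, where $q$ has finite support generating $\Z$ and $\sum_zzq(z)\ne0$. Condition (i) is automatic, (ii) holds for large $R$, and $m=\sum_zzq(z)$. Hence $Z_t$ is asymptotically standard normal along every sequence with $t\sqrt n/L^2\to\infty$. This includes ASEP and the class of processes considered on $\Z$ in \cite{QV}.

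\subsubsection{Multilane systems}
Take $w$ parallel lanes of length $\ell$. In lane $j$, particles jump forward at rate $\alpha_j$ and backward at rate $\beta_j$, with $\alpha_j+\beta_j>0$. They move between adjacent lanes at positive symmetric rates. Numbering site $i$ of lane $j$ by $iw+j$ gives a ring with $L=\ell w$, and $J_t$ is the current through a cross-section. Each lane and each rung is divergence-free, which gives (i). Condition (ii) holds by moving along the rungs and taking at most one step along a lane. Finally, $m=\sum_j(\alpha_j-\beta_j)$. Both theorems apply when this sum is nonzero, even if some lanes are driven in opposite directions.

\subsubsection{Disorder and speed change}
Let $p(x,x+1)=1$ be the only nonzero rates $p$, and let $s$ be arbitrary. The choice $s(x,x+1)=b_x\in[0,R]$ gives ASEP with bond disorder and constant drift, and the bounds hold uniformly over the realizations $(b_x)$. If $s_\eta(x,x+1)$ depends on the surrounding particles, the dynamics is in general neither attractive nor of gradient type.

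\section{Proof of the analytic expansion}\label{s4}
Reflecting the ring changes the signs of $m$ and $J_t$, and $1/R\le|m|\le R^3$. After a reflection and a change of time scale, which affect only the constants, we may assume from now on that
\[
m=1,\qquad v=v_0.
\]

\subsection{Some properties of the tilted semigroup}
For $z\in\mathbb C$ and functions $u$ on $\Omega$, define
\[
P_t(z)u(\eta):=\E_h\big[e^{z(\varphi(h_t)-\varphi(h)-vt)}u(\eta_t)\big].
\]
Here $h$ is any height function of $\eta$, and $h_t$ evolves according to $\cL$. The generator of this semigroup is the finite matrix $e^{-z\varphi}\cL e^{z\varphi}-zv$. So $P_t(z)$ is entire in $z$, and $P_t(0)=P_t$. By \eqref{phi},
\begin{equation}\label{rep}
\E e^{z(J_t-vt)}=\pi\big(e^{za}\,P_t(z)e^{-za}\big).
\end{equation}
The following three propositions hold under Assumption \ref{a1} and are proved in Section \ref{s6}. The first is the key estimate.

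\begin{prop}\label{p1}
For all $t\ge0$ and all complex $z$ with $|z|\le c/\sqrt n$, we have $\|P_t(z)\|\le8e^{2t/\tau}$.
\end{prop}

\begin{prop}\label{p2}
For all $t>0$, we have $\|P_t-\Pi\|\le C\tau/t$.
\end{prop}

\begin{prop}\label{p3}
The limit $\lim_{t\to\infty}\Var(J_t)/t$ exists and is $\asymp n/\tau$.
\end{prop}

\subsection{Proof of Theorem \ref{thm1}}
Let $\delta>0$ be a small absolute constant. In this proof, the constants implicit in $O(\delta)$ are absolute.

\emph{Step 1: Choice of the time step and of the disc.}
By Proposition \ref{p2}, there is $T_0\asymp\tau$ such that $\|P_T-\Pi\|\le\delta$ for $T\ge T_0$. Proposition \ref{p1} and the Schwarz lemma give $\|P_t(z)-P_t\|\le C|z|\sqrt n$ for $t\le2T_0$ and $|z|\le c/\sqrt n$. Proposition \ref{pT} (ii) gives $\|e^{\pm za}-1\|\le C|z|\sqrt n$ for $|z|\le1/(4\sqrt n)$. We can therefore choose a disc $\mathbb D=\{|z|<c/\sqrt n\}$ on which
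\begin{equation}\label{small}
\|P_t(z)-P_t\|\le\delta\quad(t\le2T_0),\qquad\|e^{\pm za}-1\|\le\delta.
\end{equation}

\emph{Step 2: The leading eigenvalue.}
Let $T\in[T_0,2T_0]$, $z\in\mathbb D$ and $Q:=P_T(z)$. Then $\|Q-\Pi\|\le2\delta$. Put $D_0:=\{|\zeta|<1/2\}$ and $D_1:=\{|\zeta-1|<1/4\}$. Outside these two discs $\|(\zeta-\Pi)^{-1}\|\le4$, and a Neumann series gives
\[
(\zeta-Q)^{-1}=(\zeta-\Pi)^{-1}+O(\delta).
\]
So the spectrum of $Q$ lies in $D_0\cup D_1$. The spectral projection $\Pi_z$ for $D_1$ equals $\Pi+O(\delta)$ and thus has rank one. The eigenvalue $\mu_T(z)=\operatorname{tr}(Q\Pi_z)\in D_1$ is analytic in $z$. For $k\ge1$,
\[
Q^k=\mu_T(z)^k\Pi_z+\frac1{2\pi\ii}\oint_{\partial D_0}\zeta^k\big((\zeta-Q)^{-1}-(\zeta-\Pi)^{-1}\big)\dd\zeta,
\]
because the integral of the subtracted term vanishes. Since $|\mu_T|\ge3/4$, we get
\begin{equation}\label{power}
\mu_T(z)^{-k}P_{kT}(z)=\Pi+O(\delta)\quad\text{uniformly in }k\ge1.
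\end{equation}

Set $\Lambda:=T^{-1}\log\mu_T$, with the principal logarithm. Then $|\Lambda|\le C/\tau$. For real $z$, the Perron--Frobenius theorem shows that $\mu_T(z)$ is the spectral radius of $P_T(z)$. So $\Lambda(z)$ does not depend on $T$ for real $z$, and by analyticity the same holds on $\mathbb D$.

\emph{Step 3: Conclusion.}
Every $t\ge T_0$ has the form $kT$ with $k\ge1$ and $T\in[T_0,2T_0]$. By \eqref{rep}, \eqref{small} and \eqref{power},
\[
e^{-t\Lambda(z)}\,\E e^{z(J_t-vt)}=1+O(\delta).
\]
We let $U_t$ be the principal logarithm of the left side. For $t<T_0$, \eqref{rep} and \eqref{small} give $\E e^{z(J_t-vt)}=1+O(\delta)$, and we let $U_t$ be its principal logarithm minus $t\Lambda$. This proves \eqref{main}, with $\Lambda(0)=U_t(0)=0$.

Since $J_t-vt$ is centered, $t\Lambda'(0)+U_t'(0)=0$ for all $t$. By Cauchy's estimate $U_t'(0)$ is bounded in $t$, so both terms vanish. Cauchy's estimates also give \eqref{cum}. The case $j=2$ shows that $\sigma^2=\lim_t\Var(J_t)/t$, and Proposition \ref{p3} completes the proof. \qed

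\section{Proof of the normal approximation}\label{s5}
We deduce Theorem \ref{thm2} from \eqref{main} by Cram\'er's method of conjugate measures, in the manner of \cite{St,Hw}.

Put $\Delta:=\sqrt{t/\tau}$. We may assume that $\Delta$ exceeds a large constant, since otherwise \eqref{BE} is trivial. As $\sigma\sqrt t\asymp\Delta\sqrt n$, Theorem \ref{thm1} and Cauchy's estimates show that $K(u):=\log\E e^{uZ_t}$ is analytic for $|u|<c_1\Delta$, with
\begin{equation}\label{K}
K(0)=K'(0)=0,\qquad|K''(0)-1|\le C\Delta^{-2},\qquad|K'''(u)|\le C\Delta^{-1}.
\end{equation}
After decreasing $c_1$, we also have $1/2\le K''(u)\le2$ for real $u$ in this disc.

\emph{Step 1: Normal approximation under the conjugate measures.}
Let $u$ be real with $|u|\le c_1\Delta/2$, and put $w:=\sqrt{K''(u)}$. Let $F_u$ be the distribution function of $(Z_t-K'(u))/w$ under the measure $e^{uZ_t-K(u)}\PP$. By \eqref{K}, its characteristic function is
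\[
\exp\big(K(u+\ii y/w)-K(u)-\ii yK'(u)/w\big)=\exp\big(-y^2/2+O(|y|^3/\Delta)\big),\qquad|y|\le c_2\Delta.
\]
If $c_2$ is small, this differs from $e^{-y^2/2}$ by at most $C\Delta^{-1}|y|^3e^{-y^2/4}$. Esseen's smoothing inequality yields
\begin{equation}\label{Fu}
\sup_y|F_u(y)-\Phi(y)|\le C/\Delta.
\end{equation}
For $u=0$ we have $w=1+O(\Delta^{-2})$, and \eqref{BE} follows.

\emph{Step 2: Moderate deviations.}
Let $0\le x\le c_3\Delta$ with $c_3$ small, and choose $u\in[x/2,2x]$ with $K'(u)=x$. By \eqref{K},
\[
|u-x|+|uw-x|\le\frac{Cx(1+x)}\Delta,\qquad K(u)-ux=-\frac{x^2}2+O\Big(\frac{1+x^3}\Delta\Big).
\]
The function $r(b):=\int_0^\infty e^{-by}\dd\Phi(y)=e^{b^2/2}(1-\Phi(b))$ satisfies $r(b)\asymp(1+b)^{-1}$ and $|r'(b)|\le C(1+b)^{-2}$ for $b\ge0$. Integration by parts and \eqref{Fu} give
\[
\int_{(0,\infty)}e^{-uwy}\dd F_u(y)=r(uw)+O(\Delta^{-1})=r(x)\Big(1+O\Big(\frac{1+x}\Delta\Big)\Big).
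\]
The left side, multiplied by $e^{K(u)-ux}$, equals $\PP(Z_t>x)$. This proves \eqref{Cr} for $Z_t$. The same argument applies to $-Z_t$. \qed

\section{Proofs of the propositions in Section \ref{s4}}\label{s6}
\subsection{Local comparison with TASEP}
The \emph{$x$-cell} of $h$ is the set of height functions that agree with $h$ outside $\{x,\dots,x+R-1\}+L\Z$. Its elements correspond to the rearrangements of the particles in the sites $x,\dots,x+R$, so there are at most $2^{R+1}$ of them. Let $\Pi_x$ denote averaging over the $x$-cell. On functions on $\Omega$, this is a conditional expectation under $\pi$. For $f\in\cA$ put
\[
W_x(f):=\Pi_x|f-\Pi_xf|^2,\qquad W(f):=\sum_{x=1}^LW_x(f),\qquad\cD(f):=\pi(W(f)).
\]
Then $W_x(f)$ is a function on $\Omega$, and $\cD^{1/2}$ is a seminorm. The loop decomposition in part (ii) of the next lemma follows the idea of \cite{Va,Se}.

\begin{lemma}\label{lloc}
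Let $f\in\cA$.
\begin{itemize}
\item[(i)] We have $\Gamma(f)\le CW(f)$ and
\begin{equation}\label{Poin}
W_x(f)\le C\,\Pi_x\Big(\sum_{k=x}^{x+R-1}|A_{k,k+1}f|^2\Big).
\end{equation}
Moreover, $\pi(\Gamma(f))\asymp\pi(\Gamma_0(f))\asymp\cD(f)$.
\item[(ii)] We have $\cL=\cL_0+B$ with $B=\sum_{x=1}^LB_x$, where $\Pi_xB_xf=0$ and $|B_xf|^2\le CW_x(f)$. The measure $\pi$ is invariant, and $\E J_t=vt$.
\item[(iii)] For every function $u$ on $\Omega$,
\begin{equation}\label{sec}
|\langle Bf,u\rangle|\le C\,\cD(f)^{1/2}\cD(u)^{1/2}.
\end{equation}
If $u$ is real, then also
\begin{equation}\label{wsec}
|\pi(u^2Bf)|\le C\,\cD(u)^{1/2}\,\pi\big(u^2W(f)\big)^{1/2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The squared oscillation of $f$ on an $x$-cell is at most $CW_x(f)$. A jump between $x$ and $y\in(x,x+R]$ stays in the $x$-cell, so $\Gamma(f)+\Gamma_0(f)\le CW(f)$. A cell is a graph of bounded size that is connected by nearest-neighbour exchanges, and each of its edges is a jump to the right from one of its endpoints. This gives \eqref{Poin}, and hence $\cD(f)\le C\pi(\Gamma_0(f))$.

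It remains to show that $\pi(\Gamma_0(f))\le C\pi(\Gamma(f))$. Exchanges preserve $\pi$, so
\[
\pi\big(|f(h^{x,y})-f(h)|^2\big)=2\pi(|A_{x,y}f|^2)=2\pi(|A_{y,x}f|^2).
\]
We may take the path in Assumption \ref{a1} (ii) to be self-avoiding. The exchange of $x$ and $x+1$ is then a product of at most $2R-1$ exchanges along its edges. All of them take place in $[x-R^2,x+R^2]$, which has fewer than $L$ sites. They therefore leave some value of $h$ untouched, and the product identity holds on $\cH$ as well as on $\Omega$. Each edge is used for a bounded number of $x$, so the claim follows from the Cauchy--Schwarz inequality.

(ii) For $x<y\le x+R$ let $S_{x,y}:=\sum_{k=x}^{y-1}A_{k,k+1}$, and define
\[
B_x:=\sum_{y=x+1}^{x+R}\Big(p(x,y)(A_{x,y}-S_{x,y})+p(y,x)(A_{y,x}+S_{x,y})+s_\eta(x,y)(A_{x,y}+A_{y,x})\Big).
\]
The flux through each bond equals $1$, so $\sum_{x=1}^LB_x=\cL-\cL_0$. The bound on $|B_xf|$ holds because $B_x$ involves only jumps within $x$-cells.

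For $y,y'\in[x,x+R]$, the change of variables $h\mapsto h^{y,y'}$ gives
\[
\Pi_xA_{y,y'}f=\Pi_x\big((\eta_{y'}-\eta_y)f\big).
\]
By telescoping, $\Pi_x$ annihilates the first two terms of $B_xf$. The third term is $s_\eta(x,y)(f(h^{x,y})-f(h))$, which changes sign under $h\mapsto h^{x,y}$. Hence $\Pi_xB_xf=0$, and so $\pi(Bf)=0$.

The same telescoping gives $\pi(\cL_0u)=0$ for $u$ on $\Omega$, so $\pi$ is invariant for both $\cL_0$ and $\cL$. For $f(h)=h(0)$ we obtain $\pi(\cL f)=\pi(\eta_0(1-\eta_1))=v_0$, which gives $\E J_t=vt$.

(iii) By (ii), we have $\langle B_xf,u\rangle=\langle B_xf,u-\Pi_xu\rangle$ and
\[
\pi(u^2B_xf)=\pi\big((u-\Pi_xu)(u+\Pi_xu)B_xf\big).
\]
Since $W_x(f)$ is constant on $x$-cells, $\pi(W_x(f)(\Pi_xu)^2)\le\pi(W_x(f)u^2)$. Both bounds now follow by summing over $x$ and applying the Cauchy--Schwarz inequality.
\end{proof}

The invariance of $\pi$ gives $\operatorname{Re}\langle-\cL u,u\rangle=\frac12\pi(\Gamma(u))$, and likewise for $\cL_0$. Therefore
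\begin{equation}\label{coer}
\operatorname{Re}\langle-\cL u,u\rangle\asymp\operatorname{Re}\langle-\cL_0u,u\rangle\asymp\cD(u)
\end{equation}
for all $u$ on $\Omega$. The form $\cD$ vanishes only on constants. Hence, for every real $\omega$, the operators $\ii\omega-\cL$ and $\ii\omega-\cL_0$ are invertible on the space $L^2_0$ of mean-zero functions.

\subsection{Proof of Proposition \ref{p1}}
\emph{Step 1: A supersolution for TASEP.}
Let $\theta\in\{\theta_0,-\theta_0\}$ and $\lambda:=2/\tau$. Define $\psi$ on $\cH$ by
\[
e^{\psi(h)}:=\lambda\int_0^\infty e^{-(\lambda+\theta v)t}\,\E^0_he^{\theta\varphi(h_t)}\,\dd t.
\]
By Proposition \ref{pT} (i), $\varphi(h_t)-vt$ is a martingale for TASEP. Jensen's inequality and Proposition \ref{pT} (iv) give
\begin{equation}\label{psi}
1\le e^{\psi-\theta\varphi}\le\frac{4}{2-\log2}\le4.
\end{equation}
We have $\psi(h+1)=\psi(h)+\theta$, so $\psi\in\cA$. Since TASEP preserves order and $\varphi$ is nondecreasing, $\psi/\theta$ is nondecreasing. Hence $\psi$ changes by at most $|\theta|\le1$ in any jump.

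The resolvent equation reads $(\lambda+\theta v-\cL_0)e^\psi=\lambda e^{\theta\varphi}\ge0$. Dividing by $e^\psi$ and using $e^y-1\ge y+y^2/3$ for $|y|\le1$, we obtain
\begin{equation}\label{super}
\cL_0\psi\le\theta v+\lambda-\tfrac13\Gamma_0(\psi).
\end{equation}

\emph{Step 2: A weighted energy bound.}
Let $u$ be a real function on $\Omega$, and put
\[
D:=\cD(u),\qquad G:=\pi\big(u^2\Gamma_0(\psi)\big).
\]
We claim that
\begin{equation}\label{wW}
\pi\big(u^2W(\psi)\big)\le C(G+D).
\end{equation}
Let $b_x:=\sum_{k=x}^{x+R-1}|A_{k,k+1}\psi|^2$. Then $0\le b_x\le R$ and $\sum_{x=1}^Lb_x=R\,\Gamma_0(\psi)$. We also have
\[
\Pi_x(u^2)=(\Pi_xu)^2+W_x(u)\le2u^2+2(u-\Pi_xu)^2+W_x(u).
\]
It follows that
\[
\pi(u^2\,\Pi_xb_x)=\pi\big(b_x\Pi_x(u^2)\big)\le2\pi(u^2b_x)+3R\,\pi(W_x(u)).
\]
Summing over $x$ and using \eqref{Poin} proves \eqref{wW}.

\emph{Step 3: The conjugated generator.}
For $\varepsilon\in(0,1]$, consider the operator $\cL^\varepsilon:=e^{-\varepsilon\psi}\cL e^{\varepsilon\psi}$ on $L^2(\pi)$. Let $\sum^*$ denote the sum over the possible jumps of $\cL$, weighted by their rates, and let $\nabla$ denote the increment along a jump. Then
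\[
\langle\cL^\varepsilon u,u\rangle=\langle\cL u,u\rangle+\pi\Big(u^2\sum\nolimits^*(e^{\varepsilon\nabla\psi}-1)\Big)+\pi\Big(u\sum\nolimits^*(e^{\varepsilon\nabla\psi}-1)\nabla u\Big).
\]
The first term is at most $-cD$ by \eqref{coer}.

For the second term we use $e^y-1\le y+y^2$ for $|y|\le1$. Together with \eqref{super}, \eqref{wsec} and \eqref{wW}, this bounds it by
\begin{align*}
&\varepsilon\pi(u^2\cL_0\psi)+\varepsilon\pi(u^2B\psi)+\varepsilon^2\pi\big(u^2\Gamma(\psi)\big)\\
&\qquad\le\varepsilon(\theta v+\lambda)\|u\|^2-\frac\varepsilon3G+C\varepsilon\sqrt{D(G+D)}+C\varepsilon^2(G+D).
\end{align*}

For the third term we use $|e^y-1|\le2|y|$ for $|y|\le1$. It is at most
\[
2\varepsilon\,\pi\big(u^2\Gamma(\psi)\big)^{1/2}\pi(\Gamma(u))^{1/2}\le C\varepsilon\sqrt{D(G+D)}.
\]

By Young's inequality, the two square-root terms add up to at most $\varepsilon G/6+C\varepsilon D$. Altogether,
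\[
\langle\cL^\varepsilon u,u\rangle\le\varepsilon(\theta v+\lambda)\|u\|^2-(c-C\varepsilon)D-\varepsilon\big(\tfrac16-C\varepsilon\big)G.
\]
Fix $\varepsilon=\varepsilon(R)$ so small that both brackets are nonnegative. Then $\|e^{t\cL^\varepsilon}\|\le e^{\varepsilon(\theta v+\lambda)t}$. Since $e^{t\cL^\varepsilon}$ is a real matrix, this bound holds on complex $L^2(\pi)$ as well.

\emph{Step 4: Complex tilts.}
We have $e^{t\cL^\varepsilon}u=\E_h[e^{\varepsilon(\psi(h_t)-\psi(h))}u(\eta_t)]$. So \eqref{psi} gives
\[
|P_t(\varepsilon\theta)u|\le4e^{-\varepsilon\theta vt}\,e^{t\cL^\varepsilon}|u|,
\]
and hence $\|P_t(\pm\varepsilon\theta_0)\|\le4e^{2t/\tau}$. For complex $z$ with $|z|\le\varepsilon\theta_0$ and real $X$, we have $|e^{zX}|\le e^{\varepsilon\theta_0X}+e^{-\varepsilon\theta_0X}$. Therefore
\[
|P_t(z)u|\le P_t(\varepsilon\theta_0)|u|+P_t(-\varepsilon\theta_0)|u|,
\]
and the proposition follows. \qed

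\subsection{Proof of Proposition \ref{p2}}
\emph{Step 1: A resolvent bound.}
Apply Proposition \ref{pSS} with $\varepsilon=1/16$. At a time $t=C\tau$, the operator $P_t^0-\Pi$ has norm at most $1/8$ on $L^\infty(\pi)$ and at most $2$ on $L^1(\pi)$. Its norm on $L^2(\pi)$ is then at most $1/2$. By the semigroup property, $\int_0^\infty\|P^0_t-\Pi\|\dd t\le C\tau$. So $(\ii\omega-\cL_0)^{-1}$ has norm at most $C\tau$ on $L^2_0$ for all real $\omega$.

Let $u\in L^2_0$ and $f:=(\ii\omega-\cL)u$. Let $u'\in L_0^2$ solve $(\ii\omega-\cL_0)^*u'=u$. Then $\|u'\|\le C\tau\|u\|$, and \eqref{coer} gives
\[
\cD(u)\le C\|f\|\|u\|,\qquad\cD(u')\le C\|u\|\|u'\|\le C\tau\|u\|^2.
\]
By \eqref{sec},
\[
\|u\|^2=\langle(\ii\omega-\cL_0)u,u'\rangle=\langle f,u'\rangle+\langle Bu,u'\rangle\le C\tau\|f\|\|u\|+C\big(\tau\|f\|\|u\|^3\big)^{1/2}.
\]
Thus $\|u\|\le C\tau\|f\|$, uniformly in $\omega$.

\emph{Step 2: From the resolvent to the semigroup.}
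We use the Plancherel argument of \cite{HS,Wei}. For $f\in L^2_0$, put $y(s):=\sin(\pi s/t)P_sf$ for $s\in[0,t]$ and $y(s):=0$ otherwise. Then $y$ is Lipschitz, and
\[
y'(s)-\cL y(s)=\frac\pi t\cos(\pi s/t)\,P_sf\;\mathbf 1_{[0,t]}(s).
\]
Taking Fourier transforms in $s$ and using Step 1, we get
\[
\int_0^t\sin^2(\pi s/t)\|P_sf\|^2\dd s\le\frac{C\tau^2}{t^2}\int_0^t\cos^2(\pi s/t)\|P_sf\|^2\dd s.
\]
Since $\|P_tf\|\le\|P_sf\|\le\|f\|$ for $s\le t$, this yields $\|P_tf\|\le C(\tau/t)\|f\|$. \qed

\subsection{Proof of Proposition \ref{p3}}
Since $\pi(B\varphi)=0$, there is a real $u\in L^2_0$ with $\cL u=-B\varphi$. The function $\tilde\varphi:=\varphi+u$ satisfies $\cL\tilde\varphi=v$. So $\tilde\varphi(h_t)-\tilde\varphi(h_0)-vt$ is a martingale with variance $t\,\pi(\Gamma(\tilde\varphi))$. For fixed $L$, it differs from $J_t-vt$ by a quantity that is bounded in $t$. Hence
\[
\lim_{t\to\infty}\Var(J_t)/t=\pi(\Gamma(\tilde\varphi))\asymp\cD(\tilde\varphi).
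\]
Pairing the equation $\cL u=-B\varphi$ with $u$, and using \eqref{coer} and \eqref{sec}, gives $\cD(u)\le C\cD(\varphi)$. We also have $\cL_0u=\cL_0\tilde\varphi-v=-B\tilde\varphi$, which gives $\cD(u)\le C\cD(\tilde\varphi)$ in the same way. By the triangle inequality, $\cD(\tilde\varphi)\asymp\cD(\varphi)$. Finally, $\cD(\varphi)\asymp n/\tau$ by Lemma \ref{lloc} (i) and Proposition \ref{pT} (iii). \qed

\appendix
\section{Proof of Proposition \ref{pT}}\label{app}
Let $\xi$ denote the configuration of the random height function $g$ in \eqref{phi}.

\emph{Step 1: Proof of \textup{(i)}.}
Put $F(h,g):=\min_x(h(x)-g(x))$. Raising $h$ by one at $x$, periodically, increases $F$ by one if $x$ is the only minimizer modulo $L$. Otherwise it leaves $F$ unchanged. The same is true for lowering $g$ at $x$.

If $x$ is the only minimizer, then $(\eta_x,\eta_{x+1})=(1,0)$ and $(\xi_x,\xi_{x+1})=(0,1)$. So both moves are allowed jumps, to the right for $h$ and to the left for $g$. With $\cL_0^{\leftarrow}:=\sum_{x=1}^LA_{x+1,x}$, we conclude that
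\[
\cL_0F(\cdot,g)(h)=\mathbf 1_{\{\text{the minimizer is unique modulo }L\}}=\cL_0^\leftarrow F(h,\cdot)(g).
\]
The function $g\mapsto F(h,g)+g(0)$ depends only on $\xi$, and $\pi$ is invariant for $\cL^\leftarrow_0$. Averaging over $g$, we find that $\cL_0\varphi(h)$ equals the mean rate at which $g(0)$ decreases under $\cL_0^\leftarrow$. This rate is $\pi(\xi_1(1-\xi_0))=v_0$.

\emph{Step 2: Proof of \textup{(ii)}.}
Let $\eta$ and $\xi$ be independent with law $\pi$, and write $\mathbf P$, $\mathbf E$ for their joint law and expectation. Put
\[
M:=\max_{0\le x\le L}\sum_{y=1}^x(\eta_y-\xi_y).
\]
Then $a(\eta)=-\mathbf E[M\mid\eta]$.

Let $1\le k\le n$. On $\{M\ge k\}$, let $j\le L-1$ be the first index at which the partial sum equals $k$. Exchange the entries of $\eta$ and $\xi$ at $j+1,\dots,L$, and call the result $(\eta',\xi')$. This reflection is a bijection from $\{M\ge k\}$ onto the pairs of configurations with $N+k$ and $N-k$ particles. Thus
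\[
q_k:=\mathbf P(M\ge k)=\frac{\binom L{N+k}\binom L{N-k}}{\binom LN^2}=\prod_{i=0}^{k-1}\Big(1-\frac{2i+1}{N+1+i}\Big)\Big(1-\frac{2i+1}{L-N+1+i}\Big),
\]
and $q_k=0$ for $k>n$. It follows that
\begin{equation}\label{qk}
q_k\le e^{-k^2/(2n)}\quad\text{for all }k,\qquad q_k\ge(1-k^2/n)^2\quad\text{for }k^2\le n.
\end{equation}
In particular $\mathbf Ee^{M/\sqrt n}\le C$, and Jensen's inequality gives (ii).

\emph{Step 3: Proof of \textup{(iii)}.}
The quantity $\pi(\Gamma_0(\varphi))$ is the diffusion constant computed in closed form in \cite{DEM}. We derive its order directly. Let
\[
H(h):=\frac1L\sum_{x=1}^Lh(x),\qquad V(\eta):=\sum_{x=1}^L\eta_x\eta_{x+1},\qquad u:=\varphi-H.
\]
Then $u$ is a function on $\Omega$ and $\cL_0H=(N-V)/L$. By (i), $\cL_0u=(V-\pi(V))/L$. Each TASEP jump increases $H$ by $1/L$, so
\[
\pi(\Gamma_0(\varphi))=\pi(\Gamma_0(u))+\frac2L\pi(\cL_0u)+\frac{v_0}L=\frac{v_0}L-\frac2L\Cov(u,V).
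\]
The covariances $\Cov(\eta_y,V)$ are equal for all $y$ and sum to zero over a period, so they vanish. Hence $\Cov(u,V)=\Cov(a,V)=-\Cov(M,V(\eta))$. The map $(\eta_y,\xi_y)\mapsto(\xi_{L+1-y},\eta_{L+1-y})$ preserves $M$, so $\Cov(M,V(\eta))=\Cov(M,V(\xi))$. Therefore
\begin{equation}\label{var0}
\pi(\Gamma_0(\varphi))=\frac{v_0}L+\frac1L\sum_{k=1}^nq_kd_k,\qquad d_k:=\mathbf E\big[V(\eta)+V(\xi)\mid M\ge k\big]-2\pi(V).
\end{equation}

We compute $d_k$ with the reflection of Step 2. Conditionally on $\{M\ge k\}$, the configurations $\eta'$ and $\xi'$ are independent and uniform with $N+k$ and $N-k$ particles. Put $e:=\eta'-\xi'$. Only the bonds $(j,j+1)$ and $(L,1)$ change their contributions to $V$, and $e_j=1$. This gives
\[
V(\eta)+V(\xi)=V(\eta')+V(\xi')-e_{j+1}-e_1e_L.
\]
A uniform configuration with $N'$ particles has mean $V$ equal to $N'(N'-1)/(L-1)$. So the mean of $V(\eta')+V(\xi')$ exceeds $2\pi(V)$ by $2k^2/(L-1)$.

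The sequence $e$ is exchangeable with sum $2k$, and $j\le L-1$ is a stopping time for it. Hence $e_{j+1}$ has mean $2k/L$. The mean of $\sum_ye_y^2$ is $(2N(L-N)+2k^2)/L$, so the mean of $e_1e_L$ is
\[
\frac{1}{L(L-1)}\Big(4k^2-\frac{2N(L-N)+2k^2}L\Big).
\]
Collecting the terms gives
\[
d_k=\frac{2k^2(L-1)}{L^2}-\frac{2k}L+\frac{2v_0}L.
\]
Since $1/L\le v_0\le1$ and $L\ge4$, we have $0\le d_1\le C/L$ and $d_k\asymp k^2/L$ for $k\ge2$. Also $v_0\asymp n/L$. Now \eqref{var0} and \eqref{qk} yield
\[
\pi(\Gamma_0(\varphi))\asymp\frac1{L^2}\Big(n+\sum_{k\ge2}k^2q_k\Big)\asymp\frac{n^{3/2}}{L^2}=\frac n\tau.
\]

\emph{Step 4: Proof of \textup{(iv)}.}
Run TASEP from $h$, and let $X_t:=\varphi(h_t)-\varphi(h)-v_0t$. This is a martingale with jumps of size at most one. Using the same clocks, run a second copy from
\[
h'_0:=g+\min_x\big(h(x)-g(x)\big)\le h,
\]
with $g$ independent of the clocks. Let $X'_t$ be the corresponding martingale. The configuration of the second copy is stationary, so (iii) gives $\E|X'_\tau|^2=\tau\pi(\Gamma_0(\varphi))\le Cn$.

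The process $Y_t:=\varphi(h_t)-\varphi(h'_t)$ is nonnegative, because the order is preserved. It is a martingale by (i). By \eqref{phi} and (ii), its mean is
\[
\varphi(h)-\mathbf E\min_x\big(h(x)-g(x)\big)-\mathbf E\varphi(g)=-\pi(a)\le C\sqrt n.
\]
Since $X_\tau=X'_\tau+Y_\tau-Y_0$, we obtain $\E^0_h|X_\tau|\le C\sqrt n$, uniformly in $h$.

By Doob's inequality, there is $b=C\sqrt n\ge1$ such that $\sup_{t\le\tau}|X_t|\ge b$ has probability at most $1/2$ from every initial state. When $|X|$ first reaches $2kb$, it is at most $(2k+1)b$. To reach $2(k+1)b$ it then needs a further increment of size at least $b$. The strong Markov property gives
\[
\PP_h^0\Big(\sup_{t\le\tau}|X_t|\ge2kb\Big)\le2^{-k}\quad\text{for all }k\ge0.
\]
Hence $\E_h^0\exp(\theta_0\sup_{t\le\tau}|X_t|)\le2$ for all $h$, provided that $c_0$ is small. Applying the Markov property at the multiples of $\tau$ proves (iv). \qed

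\end{document}
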